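\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Flexibility between the exponents $1/3$ and $1/2$]{The Monge-Amp\`ere system: \\ convex integration between the exponents $1/3$ and $1/2$ \\ in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Monge-Amp\`ere system and the isometric immersion system, in dimension $d\geq 3$ and codimension $k\geq 1$, are flexible up to the regularity $\mathcal{C}^{1,\alpha_0}$, where $\alpha_0=\frac{4-\nu}{8+\nu}$ and $\nu=\binom{d-k+1}{3}/\binom{d}{3}$ (with $\nu=0$ for $k\geq d-1$). This exponent lies between $1/3$ and $1/2$, and for large $d$ it is governed by the ratio $k/d$. It equals $\frac{d+1}{3d-1}$ in codimension two and exceeds $0.476$ once $k\geq \frac d2+1$. The exponents published so far for $k\leq d(d-1)/2$ are all below $1/3$, and they tend to zero as $d\to\infty$ when $k=O(d)$. The proof uses a part of the defect as an additional codimension, and runs different codimensions on different time scales.
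\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the H\"older regularity that convex integration can reach for the Monge-Amp\`ere system, in dimension $d\geq 3$ and codimension $k\geq 1$:
\begin{equation}\label{MA}
\mathfrak{Det}\,\nabla^2v=\big[\langle\partial_{is}v,\partial_{jt}v\rangle-\langle\partial_{it}v,\partial_{js}v\rangle\big]_{i,j,s,t}=F,
\qquad v:\omega\subset\R^d\to\R^k.
\end{equation}
The system was introduced in \cite{L1}. It prescribes the leading order curvature of a shallow graph, and it is the small slope limit of the isometric immersion system:
\begin{equation}\label{II}
(\nabla y)^T\nabla y=g,\qquad y:\omega\to\R^{d+k}.
\end{equation}
Its weak form is the von K\'arm\'an system:
\begin{equation}\label{VK}
\frac12(\nabla v)^T\nabla v+\sym\nabla w=A,\qquad v:\omega\to\R^k,\quad w:\omega\to\R^d.
\end{equation}
Indeed, the operator $(\mathfrak{C}A)_{ij,st}=\partial_{is}A_{jt}+\partial_{jt}A_{is}-\partial_{it}A_{js}-\partial_{js}A_{it}$ annihilates symmetric gradients, and $\mathfrak{Det}\,\nabla^2v=-\mathfrak{C}\big(\frac12(\nabla v)^T\nabla v\big)$. The last formula defines weak solutions of (\ref{MA}), and (\ref{VK}) implies (\ref{MA}) with $F=-\mathfrak{C}A$.

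\bigskip

\noindent To state the main result, we set:
\begin{equation}\label{alpha0}
\alpha_0=\frac{4-\nu}{8+\nu},\qquad
\nu=\frac{(d-k+1)(d-k)(d-k-1)}{d(d-1)(d-2)}\;\mbox{ for } k\leq d-1,\qquad \nu=0\;\mbox{ for }k\geq d.
\end{equation}

\begin{theorem}\label{th_final}
Let $\omega\subset\R^d$ be open and bounded, with $d\geq 3$, and let $k\geq 1$. Assume that $v\in\mathcal{C}^1(\bar\omega,\R^k)$, $w\in\mathcal{C}^1(\bar\omega,\R^d)$ and $A\in\mathcal{C}^{0,\beta}(\bar\omega,\R^{d\times d}_\sym)$, where $\beta\in(0,1]$, satisfy:
$$A-\Big(\frac12(\nabla v)^T\nabla v+\sym\nabla w\Big)>0\quad\mbox{ on }\;\bar\omega.$$
Then, for every $\epsilon>0$ and every exponent:
\begin{equation}\label{range}
0<\alpha<\min\Big\{\frac\beta2,\alpha_0\Big\},
\end{equation}
there is a solution $\tilde v\in\mathcal{C}^{1,\alpha}(\bar\omega,\R^k)$, $\tilde w\in\mathcal{C}^{1,\alpha}(\bar\omega,\R^d)$ of (\ref{VK}) with $\|\tilde v-v\|_0+\|\tilde w-w\|_0\leq\epsilon$.
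\end{theorem}

\begin{corollary}\label{cor_MA}
Let $F=-\mathfrak{C}A$ for some $A\in\mathcal{C}^{0,1}(\bar\omega,\R^{d\times d}_\sym)$. For every $\alpha<\alpha_0$, the weak solutions of (\ref{MA}) of class $\mathcal{C}^{1,\alpha}$ are dense in $\mathcal{C}^0(\bar\omega,\R^k)$.
\end{corollary}

\noindent The Nash-Kuiper theorem holds with the same exponent:

\begin{theorem}\label{th_II}
Let $\omega\subset\R^d$ be open, bounded, contractible and smooth, with $d\geq3$, and let $k\geq1$. Let $g\in\mathcal{C}^{0,\beta}(\bar\omega,\R^{d\times d}_\sym)$, and let $y\in\mathcal{C}^1(\bar\omega,\R^{d+k})$ be an immersion with $(\nabla y)^T\nabla y<g$ on $\bar\omega$. Then, for every $\alpha$ in the range (\ref{range}), $y$ is a uniform limit of solutions of (\ref{II}) of class $\mathcal{C}^{1,\alpha}(\bar\omega,\R^{d+k})$.
\end{theorem}

\noindent Some values of the exponent are:
$$\begin{array}{c|c|c|c|c|c}
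k & 1 & 2 & k/d\to c\in[0,1],\; d\to\infty & \geq \frac d2+1 & \geq d-1\\ \hline
\rule{0pt}{4.5ex}\alpha_0 & \dfrac13 & \dfrac{d+1}{3d-1} & \to\dfrac{4-(1-c)^3}{8+(1-c)^3} & \geq\dfrac{31}{65} & \dfrac12
\end{array}$$

\bigskip

\noindent Nash \cite{Nash} and Kuiper \cite{Kuiper} proved that (\ref{II}) is flexible in $\mathcal{C}^1$. The largest exponent for which flexibility persists in low codimension is not known. The two usual candidates are the Onsager exponent $1/3$, and the exponent $1/2$ put forward by Gromov \cite[Question 36]{Gromov}, which is critical in a related boundary value problem \cite{DI}. For surfaces in $\R^3$, flexibility fails above $2/3$ by the work of Borisov, see \cite{CDS}. The flexibility exponent for surfaces was raised from $1/7$ \cite{CDS,LP} to $1/5$ \cite{DIS,CS} and to $1/3$ \cite{CHI,CHI2}. For (\ref{VK}) with $d=2$ and general $k$, Lewicka \cite{L2} obtained $\frac{1}{1+4/k}$, and Inauen and Lewicka \cite{IL} later reached every $\alpha<1$ for $k\geq2$.

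In dimension $d\geq3$ the published exponents are $\frac{1}{2d-1}$ for $k=1$ \cite{In}, $\frac1{d+1}$ for $k=d$ \cite{Zhao}, and $\frac{k}{k+d(d+1)}$ for general $k$ \cite{L1,LL}. Every $\alpha<1$ is attained for $k>d(d-1)/2$ \cite{CHIL,IL2}, a result that goes back to K\"all\'en \cite{Kallen} for larger $k$. Lewicka and Li \cite{LL} ask how to interpolate between the results for $k=1$ and for $k>d(d-1)/2$. Theorems \ref{th_final} and \ref{th_II} improve the listed exponents for all $d\geq3$ and $1\leq k\leq d(d-1)/2$. They place the flexibility threshold strictly above $1/3$ whenever $k\geq2$, by a margin that does not degenerate with the dimension if $k/d$ stays bounded away from $0$.

We do not determine the threshold. In particular, we reach $1/2$ only for $k\geq d-1$, we obtain nothing new for surfaces, and we do not claim that $\alpha_0$ is optimal.

\subsection{Overview of the paper: sections \ref{sec_step} and \ref{sec_stage}}

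For symmetric matrix fields $b=(b^1,\ldots,b^k)$ and a map $u=(u^1,\ldots,u^k)$, we write:
$$\N_b(u)=\sum_{p=1}^k\big(\nabla u^p\otimes\nabla u^p-2u^pb^p\big).$$
Modulo a symmetric gradient, this is the change of the left hand side of (\ref{VK}) when $v$ is replaced by $v+\sqrt2u$ and $b=\nabla^2v/\sqrt2$. As in \cite{IL2}, we do not require the fields $b^p$ to be Hessians. The main technical result is the following ``stage''.

\begin{theorem}\label{thm_stage}
Let $d\geq3$, $k\geq1$ and $0<\rho<\rho_0=\frac{4-\nu}{6}$. There is $K=K(d,k,\rho)$ with the following property. Let $\delta,l>0$, and let $R,b^1,\ldots,b^k\in\mathcal{C}^\infty(\R^d,\R^{d\times d}_\sym)$ satisfy:
\begin{equation}\label{stage_ass}
R\geq\frac\delta2\Id_d,\qquad \|\nabla^{(j)}R\|_0\leq C_j\frac{\delta}{l^{j}},\qquad \|\nabla^{(j)}b^p\|_0\leq C_j\frac{\delta^{1/2}}{l^{j+1}}\qquad\mbox{ for all }j\geq0.
\end{equation}
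Then, for every $\sigma\geq\sigma_0$, there exist $u\in\mathcal{C}^\infty(\R^d,\R^k)$ and $z\in\mathcal{C}^\infty(\R^d,\R^d)$ such that:
\begin{align}
&\|R-\N_b(u)-\sym\nabla z\|_0\leq C\delta\sigma^{-\rho},\qquad \|\nabla^2u\|_0\leq C\frac{\delta^{1/2}}{l}\sigma^{1-\rho},\label{stage1}\\
&\|\nabla^{(j)}u\|_0\leq C\sigma^K\delta^{1/2}l^{1-j},\qquad \|\nabla^{(j)}z\|_0\leq C\sigma^K\delta\, l^{1-j}\qquad\mbox{ for }j=0,1,2.\label{stage2}
\end{align}
The constants $C$ and $\sigma_0$ depend only on $d,k,\rho$ and the sequence $\{C_j\}$.
\end{theorem}

\noindent We measure the progress of the construction by the height $h$ of the current corrugations. A direction has {\em rate} $\rho$ if the defect in that direction decays like $h^\rho$. A common rate $\rho$ for all directions yields the exponent $\rho/(2-\rho)$, so that the rates $1/2$ and $2/3$ correspond to the exponents $1/3$ and $1/2$.

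Section \ref{sec_step} contains the ``step'', in which one codimension removes one row of the defect. It combines K\"all\'en's iteration \cite{Kallen} with the iterated integration by parts of Cao, Hirsch and Inauen \cite{CHI2}, which Inauen \cite{In} applied row by row. We need it relative to a rotating and very anisotropic frame, and we use H\"ormander's slowly varying metrics \cite{Hor} to state the estimates.

Section \ref{sec_stage} rests on two further ideas. The first is that {\em a part of the defect can serve as a codimension}. If the defect contains a term $\eta\otimes\eta$, then other terms can be removed by changing $\eta$ to $\eta+\nabla u$, while $v$ is left untouched. This takes over the role of the linear reduction of the defect in \cite[Lemma 2.3]{L2}, which is specific to $d=2$.

The second is that {\em different directions can run on different time scales}. Suppose that $n$ directions are being reduced at the rate $\rho$, and that one more direction is reduced at the rate $\gamma$ by a codimension of its own. Its corrugations leave in the other rows an error of relative size $1/\lambda$, which oscillates $\lambda$ times too fast, but only in that one direction. We set this error aside until $h$ has decreased by the factor $\lambda^{2/(2-\gamma)}$, when it no longer oscillates too fast. By then the defect in the $n$ directions has decreased by $\lambda^{2\rho/(2-\gamma)}$, so the error can still be absorbed if:
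$$2\rho+\gamma<2.$$
The two ideas together give the rate $1/2$ in codimension one. Each further codimension then raises one direction from the rate $\rho$ to $2-2\rho$. Averaging over the directions, in the spirit of the rotation of codimensions in \cite{L1,L2}, leads to the formula for $\rho_0$.

\subsection{Overview of the paper: sections \ref{sec_NK} to \ref{sec_II}}

In section \ref{sec_NK} we iterate the stage, with a fixed large $\sigma$, and obtain:

\begin{theorem}\label{th_NK}
There is $\epsilon_0=\epsilon_0(d,k)>0$ with the following property. Let $\omega$, $A$ and $\alpha$ be as in Theorem \ref{th_final}. Let $v,w$ be smooth on a neighbourhood of $\bar\omega$, on which:
$$\Big|A-\Big(\frac12(\nabla v)^T\nabla v+\sym\nabla w\Big)-\delta_0\Id_d\Big|\leq\epsilon_0\delta_0$$
for some $\delta_0\in(0,1)$. Then $(v,w)$ is a uniform limit on $\bar\omega$ of $\mathcal{C}^{1,\alpha}$ solutions of (\ref{VK}).
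\end{theorem}

\noindent Theorem \ref{th_final} and Corollary \ref{cor_MA} are deduced in section \ref{sec_final}. In section \ref{sec_II} we apply the same stage to (\ref{II}), following the transfer principle of Inauen and Lewicka \cite{IL2}. Since the bounds (\ref{stage2}) are weaker than their hypothesis, we give the argument in full.

\subsection{Notation}

Functions in $\mathcal{C}^{m,\alpha}(\bar\omega)$ are restrictions of functions in $\mathcal{C}^{m,\alpha}(\R^d)$, and $\|\cdot\|_0$ is the supremum norm. We identify vector fields such as $w$ with $1$-forms, and write $\eta^2=\eta\otimes\eta$.

In sections \ref{sec_step} and \ref{sec_stage} all fields are smooth on $\R^d$, and $\nabla$ is the Euclidean derivative. The objects there depend on a large parameter, called $\sigma$, $\kappa$ or $\mu$. The symbol $\lesssim$ denotes an inequality between numbers or quadratic forms, valid up to a constant independent of that parameter and of $x$. Each statement is claimed for all sufficiently large values of the parameter. The threshold and the constants in a conclusion depend only on $d,k$, on the exponents in the statement, and on the constants in the assumptions. Exponents denoted by $K$ do not depend on the constants in the assumptions.

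\section{Convex integration: the basic ``step'' and preparatory statements}\label{sec_step}

For a Riemannian metric $G$ on $\R^d$, a number $m>0$ and a covariant tensor field $T$, we write:
$$T\in S(m,G)\quad\mbox{ if }\quad |\nabla^{(j)}T|_G\lesssim m\quad\mbox{ for every }j\geq0.$$
If $T$ has order $p$, then:
\begin{equation}\label{mono}
T\in S(m,G),\quad G'\gtrsim\lambda G,\quad\lambda\gtrsim1\qquad\Longrightarrow\qquad T\in S(\lambda^{-p/2}m,G').
\end{equation}

\begin{definition}
A {\em scale} $\s=(h,\theta)$ consists of a number $h>0$, called its height, and a coframe $\theta=(\theta_1,\ldots,\theta_d)$ on $\R^d$ such that:
$$\nabla\theta_i\in S(h,G),\qquad\mbox{ where }\quad G=h^{-2}\sum_{i=1}^d\theta_i^2.$$
We put $S_\s(m)=S(m,G)$. We write $\s\prec\s'$ if $h'\leq h$ and $h'G'\gtrsim hG$.
\end{definition}

\noindent One may think of $\sum\theta_i^2$ as the size of the defect, of $hG$ as the size of the Hessians, and of the unit balls of $G$ as the regions where the data are roughly constant. We record three elementary facts.

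\smallskip

(S1) If $\s\prec\s'$, then by (\ref{mono}) every $2$-tensor in $S_\s(mh)$ belongs to $S_{\s'}(mh')$. In particular, if $\theta_i'=c_i\theta_i$ with constants $(h'/h)^{1/2}\leq c_i\leq1$, then $\s'=(h',\theta')$ is a scale and $\s\prec\s'$.

\smallskip

(S2) Let $\{X_i\}$ be the $G$-orthonormal frame with $\theta_i(X_j)=h\delta_{ij}$. Differentiating these relations shows that all derivatives of $X_j$ are bounded with respect to $G$. If $\nabla\theta_i\in S_\s(\epsilon h)$ for all $i$, with $\epsilon\leq1$, then the derivatives of positive order are $\lesssim\epsilon$. Hence a tensor lies in $S_\s(m)$ if and only if its components in this frame do. We call $T(X_i,\cdot)$ the $i$-th {\em row} of a symmetric tensor $T$.

\smallskip

(S3) Since $|\nabla G|_G\lesssim1$, the metric $G$ is slowly varying. By \cite[Lemma 18.4.4]{Hor}, applied to $G/\epsilon^2$, for every small fixed $\epsilon$ there are a locally finite family of ellipsoids $\mathcal{E}=\{x:|x-x_{\mathcal E}|_{G(x_{\mathcal E})}<\epsilon\}$ and functions $\chi_{\mathcal E}\in\mathcal{C}_c^\infty(\mathcal{E})$, uniformly in $S_\s(1)$, such that $\sum\chi_{\mathcal E}^2=1$. The number of ellipsoids that meet a given one is bounded independently of $\epsilon$. On $\mathcal{E}$ we have $|\theta_i-\theta_i(x_{\mathcal E})|_G\lesssim\epsilon h$.

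\medskip

\noindent The ``step'' removes one row of the defect, to any order of accuracy. It leaves in the other rows an error of the same size as the original defect.

\begin{lemma}\label{lem_step}
Let $\s=(h,\theta)$ be a scale, and let $X$ be one of the fields $X_i$. Let $b\in S_\s(h)$ and $T\in S_\s(h^2)$ be symmetric, with $T(X,X)\gtrsim h^2$. Fix an integer $J$. Then, for large $\mu$, there exist a function $u$, a $1$-form $z$ and symmetric tensors $Z,Z'$ such that:
$$T=\N_b(u)+\sym\nabla z+Z+Z',\qquad Z(X,\cdot)=0,$$
$$u\in S(h/\mu,\mu^2G),\qquad z,Z\in S(h^2/\mu^2,\mu^2G),\qquad Z'\in S(\mu^{-J}h^2,\mu^2G).$$
\end{lemma}

\begin{proof}
By homogeneity we may take $h=1$. We also take $X=X_1$.

\smallskip

{\bf 1. (Directions)} Let $\tau_0=T(X,\cdot)$. For each ellipsoid $\mathcal{E}$ in (S3), consider the constant covectors:
$$\xi=\theta_1(x_{\mathcal E})\pm L\theta_i(x_{\mathcal E}),\qquad i=2,\ldots,d.$$
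We index all of them by $\iota$, and write $\chi_\iota$ for the corresponding cut-off. Assign to them uniformly bounded positive integers $n_\iota\leq n_*$, which are distinct whenever the two ellipsoids meet or coincide. On $\mathcal{E}$, expand a $1$-form $\tau$ as $\sum_i\tau^i\theta_i(x_{\mathcal E})$, and put:
$$p_\iota[\tau]=\frac1{\xi_\iota(X)}\Big(\frac{\tau^1}{2(d-1)}\pm\frac{\tau^i}{2L}\Big).$$
We fix $L$ large and then $\epsilon$ small, so that $|\xi_\iota(X)-1|\leq1/(4n_*)$ on $\mathcal{E}$, and $p_\iota[\tau]\gtrsim1$ for all $\tau$ uniformly close to $\tau_0$. With $c_\iota[\tau]=\chi_\iota(2p_\iota[\tau])^{1/2}$ we have:
\begin{equation}\label{decomp}
\frac12\sum_\iota c_\iota[\tau]^2\,\xi_\iota(X)\,\xi_\iota=\tau.
\end{equation}

{\bf 2. (K\"all\'en's iteration)} Let $\Phi(\tau)$ be the first row of $\sum_\iota(\nabla c_\iota[\tau])^2/(2n_\iota^2)$, and define $\tau_{j+1}=\tau_0-\mu^{-2}\Phi(\tau_j)$. The map $\Phi$ is a smooth first order differential expression. By induction, $\tau_{j+1}-\tau_j\in S_\s(\mu^{-2j-2})$. We set $c_\iota=c_\iota[\tau_J]$ and:
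$$u=\sum_\iota\frac{c_\iota}{\mu n_\iota}\sin\big(\mu n_\iota\langle\xi_\iota,x\rangle\big).$$
Then $u\in S(1/\mu,\mu^2G)$. Expanding the square gives:
$$\N_b(u)=T_0+\sum\mathrm{Re}\big(e^{\mathrm{i}\mu\langle\zeta,x\rangle}B\big),\qquad T_0=\sum_\iota\Big(\frac{c_\iota^2}{2}\xi_\iota^2+\frac{(\nabla c_\iota)^2}{2\mu^2n_\iota^2}\Big).$$
By (\ref{decomp}), the first row of $T-T_0\in S_\s(1)$ equals $\tau_{J+1}-\tau_J\in S_\s(\mu^{-2J-2})$. In the oscillating sum, the coefficients $B\in S_\s(1)$ are symmetric, and their supports have bounded overlap. Each $\zeta$ is one of $n_\iota\xi_\iota$, $\;n_\iota\xi_\iota+n_{\iota'}\xi_{\iota'}$, or $n_\iota\xi_\iota-n_{\iota'}\xi_{\iota'}$ with $\iota\neq\iota'$. Therefore $|\zeta|_G\lesssim1$ and $|\zeta(X)|\geq1/2$ on the support of $B$.

\smallskip

{\bf 3. (Integration by parts)} For such $\zeta$ and $B$, there is a unique $1$-form $W\in S_\s(1)$, supported in the support of $B$, for which $B-\sym(\mathrm{i}\zeta\otimes W)$ has zero first row. Writing $E=e^{\mathrm{i}\mu\langle\zeta,x\rangle}$, we have:
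$$EB=\sym\nabla\Big(\frac{EW}\mu\Big)+E\big(B-\sym(\mathrm{i}\zeta\otimes W)\big)-\frac E\mu\,\sym\nabla W.$$
The last term has the same form as $EB$ and is smaller by the factor $\mu$. After $J$ repetitions, $EB$ becomes the sum of a symmetric gradient, a tensor with zero first row, and a remainder in $S(\mu^{-J},\mu^2G)$. We collect these terms, with the opposite sign, in $z$, $Z$ and $Z'$ respectively. Finally, we add to $Z'$ the terms of $T-T_0$ containing $\theta_1$, and to $Z$ its other terms. Each derivative of $E$ costs at most a factor $\lesssim\mu$ with respect to $G$, which gives the stated bounds.
\end{proof}

\noindent We will use two identities, both checked by expansion. The first allows us to add perturbations one after another, provided that $b$ is updated:
\begin{equation}\label{add}
\N_b(u)+\N_{b+\nabla^2u}(\bar u)=\N_b(u+\bar u)-2\,\sym\nabla\Big(\sum_p\bar u^p\nabla u^p\Big).
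\end{equation}
The second says that any $1$-form $\eta$ acts as a codimension. For a scalar $u$:
\begin{equation}\label{borrow}
\eta^2+\N_{\sym\nabla\eta}(u)=(\eta+\nabla u)^2-2\,\sym\nabla(u\eta).
\end{equation}

\noindent We also quote the mollification estimates \cite[Lemma 2.1]{CDS}, and the $\mathcal{C}^1$ approximation result \cite[Theorem 5.2]{L1}.

\begin{lemma}\label{lem_moll}
Let $\phi_l$ be a standard radial mollifier supported in $B_l(0)$. For all $j\geq0$:
$$\|\nabla^{(j)}(f\ast\phi_l)\|_0\leq Cl^{-j}\|f\|_0,\qquad \|f-f\ast\phi_l\|_0\leq C\min\big\{l^\beta\|f\|_{0,\beta},\,l\|\nabla f\|_0,\,l^2\|\nabla^2f\|_0\big\},$$
$$\big\|\nabla^{(j)}\big((f_1f_2)\ast\phi_l-(f_1\ast\phi_l)(f_2\ast\phi_l)\big)\big\|_0\leq Cl^{2-j}\|\nabla f_1\|_0\|\nabla f_2\|_0.$$
\end{lemma}

\begin{lemma}\label{lem_pre}
Let $v,w,A$ be smooth on the closure of an open bounded set, on which the defect $A-\frac12(\nabla v)^T\nabla v-\sym\nabla w$ is positive definite. For every $\epsilon>0$ there are smooth $\tilde v,\tilde w$, uniformly within $\epsilon$ of $v,w$, whose defect has supremum norm at most $\epsilon$.
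\end{lemma}

\section{The ``stage'': a proof of Theorem \ref{thm_stage}}\label{sec_stage}

The dimension $d$ is fixed, and we argue by induction on the number $n\leq d$ of {\em active} directions. The other directions are {\em passive}. In their rows we allow arbitrary errors of polynomial size, which will be dealt with at a higher level of the induction.

\begin{definition}\label{def_move}
Let $0\leq n\leq d$ and $k\geq0$. An {\em $(n,k)$-state} $(\s,b,R)$ consists of a scale $\s=(h,\theta)$ and symmetric tensors $b^1,\ldots,b^k\in S_\s(h)$, $R\in S_\s(h^2)$, such that:
$$R\gtrsim\sum_{i\leq n}\theta_i^2\quad\mbox{ on the distribution }\quad V=\bigcap_{i>n}\ker\theta_i.$$
A {\em move} with ratio $\sigma$ and passive rate $r\in(0,1)$ leads from this state to an $(n,k)$-state $(\s',b',R')$ if $\s\prec\s'$, $\;h'=h/\sigma$, $\;\theta_i'=\sigma^{-r/2}\theta_i$ for $i>n$, and there are $u,z,Z$ with:
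\begin{align}
&b'=b+\nabla^2u,\qquad R=R'+\N_b(u)+\sym\nabla z+Z,\qquad Z=0\;\mbox{ on }V\times V,\label{move1}\\
&u\in S_{\s'}(\sigma^Kh'),\qquad z,Z\in S_{\s'}(\sigma^Kh'^2)\qquad\mbox{ for some exponent }K.\label{move2}
\end{align}
A number $\rho\in(0,1)$ is an {\em $(n,k)$-rate} if, for every $r\in(0,1)$ and all large $\sigma$, every $(n,k)$-state admits a move with $\theta_i'=\sigma^{-\rho/2}\theta_i$ for $i\leq n$.
\end{definition}

\noindent Every $\rho\in(0,1)$ is a $(0,k)$-rate: take $u=0$, $z=0$, $R'=0$ and $Z=R$. An $(n,k)$-rate is also an $(n,k+1)$-rate. By (\ref{add}) and (\ref{mono}), a fixed number of consecutive moves with the same passive rate is a move, whose ratio is the product of the ratios. The next lemma shows that an upper bound on the new coframe is all that we need.

\begin{lemma}\label{lem_reset}
Let $r_1,\ldots,r_n\in(0,1)$. Assume that every $(n,k)$-state admits a move with:
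$$\sum_{i\leq n}\theta_i'^2\lesssim\sum_{i\leq n}\sigma^{-r_i}\theta_i^2.$$
Then every $(n,k)$-state admits a move, with the same ratio and passive rate, in which $\theta_i'=\sigma^{-r_i/2}\theta_i$ for $i\leq n$. In particular, any positive number below a rate is a rate.
\end{lemma}

\begin{proof}
Let $R_\infty=\sum_{i\leq n}\sigma^{-r_i}\theta_i^2$. For large $\sigma$, the triple $(\s,b,R-R_\infty)$ is a state. Apply the assumed move to it, and add $R_\infty$ to the resulting $R'$. By (S1), the height $h/\sigma$ and the required coframe form a scale that follows $\s$ in the order $\prec$. Its metric dominates the metric produced by the move, so all the upper bounds persist. The lower bound holds because $R'+R_\infty\geq R_\infty$ on $V$.
\end{proof}

\noindent The main work is in the following lemma. Part (i) adds one active direction and one codimension. Part (ii) adds two active directions and no codimension, but it reduces only the first of the two.

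\begin{lemma}\label{lem_key}
Let $\rho$ be an $(n,k)$-rate, and let:
$$\rho<\gamma<1,\qquad 2\rho+\gamma<2.$$
Fix $r\in(0,1)$ and $\epsilon\in(0,\rho)$, and write $Q=\sum_{i\leq n}\theta_i^2$.
\begin{itemize}
\item[(i)] Every $(n+1,k+1)$-state admits a move with ratio $\sigma$ and passive rate $r$, such that:
$$\sum_{i\leq n}\theta_i'^2\lesssim\sigma^{\epsilon-\rho}Q,\qquad \theta_{n+1}'^2\lesssim\sigma^{\epsilon-\gamma}\big(Q+\theta_{n+1}^2\big).$$
\item[(ii)] If $k\geq1$, every $(n+2,k)$-state admits a move with ratio $\sigma$ and passive rate $r$, such that:
$$\sum_{i\leq n}\theta_i'^2\lesssim\sigma^{\epsilon-\rho}Q,\qquad \theta_{n+1}'^2\lesssim\sigma^{\epsilon-\gamma}\big(Q+\theta_{n+1}^2+\theta_{n+2}^2\big),\qquad \theta_{n+2}'^2\lesssim\theta_{n+2}^2+\sigma^\epsilon Q.$$
\end{itemize}
\end{lemma}

\begin{proof}
We prove (ii), and explain the changes needed for (i) in step 9. Put:
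$$I=\{1,\ldots,n\},\qquad s=n+1,\qquad c=n+2,\qquad O=\{n+3,\ldots,d\}.$$
The field $b^*=b^k$ is reserved for the direction $s$. The directions in $I$ will use $b^1,\ldots,b^{k-1}$ and a codimension borrowed from the direction $c$. To {\em discard} a term that contains a factor $\theta_o$ with $o\in O$ means to put it into the tensor $Z$ of (\ref{move1}).

\smallskip

{\bf 1. (Preparing the data)} After discarding, $R$ is a uniformly positive quadratic form in $\theta_1,\ldots,\theta_{n+2}$. Completing the square first in $\theta_s$ and then in $\theta_c$, we get:
$$R=\vartheta^2+\eta_0^2+P_0.$$
Here $\vartheta,\eta_0\in S_\s(h)$, the form $\eta_0$ is a combination of $\theta_c$ and $\{\theta_i\}_{i\in I}$, and $P_0\gtrsim Q$ is a quadratic form in $\{\theta_i\}_{i\in I}$ with coefficients in $S_\s(1)$. Replacing $\theta_s,\theta_c$ by $\vartheta,\eta_0$ changes the metric $G$ of $\s$ to an equivalent one.

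\smallskip

{\bf 2. (Parameters and scales)} Fix $\bar r<1$ with $\bar r>\max\{r,\gamma,1/2\}$. Let $K\geq1$ be the exponent in (\ref{move2}) for the moves that realize the $(n,k)$-rate $\rho$ with the passive rate $\bar r$. Choose an integer $m$ such that:
$$m(2-2\rho-\gamma)\geq6K+7.$$
For a large parameter $\kappa$, set:
$$a=\kappa^{2K+1},\qquad B=\kappa^{3K+1},\qquad t^2=\kappa^{-(m+1)\rho-1},\qquad \Lambda=B/t,\qquad \mu=\kappa^{1-\bar r}.$$
Comparing exponents, we find:
\begin{equation}\label{param}
\mu^2\leq\kappa,\qquad (\mu\Lambda/t)^2\leq\kappa^{m(2-\gamma)}.
\end{equation}
The construction has $N$ rounds, where $N$ is a large fixed integer. We define $\kappa$ through $\sigma=a\Lambda^2\kappa^N$. Thus $\sigma=\kappa^{N+N_1}$ with $N_1$ independent of $N$. We take $N$ so large that:
\begin{equation}\label{Nlarge}
\kappa^{-N\rho}\leq\sigma^{\epsilon-\rho},\qquad \kappa^{-N\gamma}\leq\sigma^{\epsilon-\gamma},\qquad \kappa^{-N\bar r}\leq\sigma^{-r},\qquad \kappa^{2K}\leq\sigma^\epsilon.
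\end{equation}
We will construct $1$-forms $\eta_j$ for $j=0,\ldots,N$. They determine two sequences of scales. The scale $\s_j$ has the height $h_j=\kappa^{-j}ht/(a\Lambda^2)$ and the coframe:
$$e_i^j=\kappa^{-j\rho/2}\theta_i\;\;(i\in I),\qquad e_s^j=\frac{\kappa^{-j\gamma/2}}{\Lambda}\vartheta,\qquad e_c^j=\frac{\eta_j}{a},\qquad e_o^j=\kappa^{-j\bar r/2}\theta_o\;\;(o\in O).$$
The scale $\tilde\s_j$ has the height $th_j$, the covector $\Lambda e_s^j$, and the covectors $te_i^j$ for $i\neq s$. Their metrics $G_j\leq\tilde G_j$ differ only in the term with $e_s^j$, which in $\tilde G_j$ is multiplied by $(\Lambda/t)^2$.

Since $\Lambda\geq a$, we have $h_0G_0\gtrsim(a/t)hG$. By (\ref{mono}):
\begin{equation}\label{old}
\nabla\theta_i,\;\nabla\vartheta,\;\nabla\eta_0,\;b^p\;\in S_{\s_0}(th_0/a).
\end{equation}

\smallskip

{\bf 3. (Induction hypothesis)} We say that the {\em remaining defect} is $R_j$ if $R=R_j+\N_b(u)+\sym\nabla z+Z$, where $u$ is the sum of the perturbations made so far and $Z$ is the sum of the discarded terms. In view of (\ref{add}), we keep the letters $b^p$ for the updated fields $b^p+\nabla^2u^p$. We claim the following for $j=0,\ldots,N$.

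\begin{itemize}
\item[(a)] $\nabla\eta_j\in S_{\s_j}(h_j)$. If $j\geq1$, then $\eta_j-\eta_{j-1}$ is a combination of $\{e_i^j\}_{i\in I\cup\{c\}}$ with coefficients $\lesssim\kappa^K$.
\item[(b)] $b^1,\ldots,b^{k-1}\in S_{\s_j}(h_j)$ and $b^*\in S_{\tilde\s_j}(th_j)$.
\item[(c)] The remaining defect is:
\begin{equation}\label{remain}
R_j=\eta_j^2+\kappa^{-j\gamma}\vartheta^2+P_j+Y_j+\sum_{j-m\leq i<j}Z_i+\sum_{i<j}Z_i'.
\end{equation}
Here $P_j\in S_{\s_j}(h_j^2)$ is a quadratic form in $\{e_i^j\}_{i\in I}$, with $P_j\gtrsim\kappa^{-j\rho}Q$. The tensor $Y_j\in S_{\s_j}(Bh_j^2)$ is the symmetric product of $e_s^j$ and a $1$-form. The errors $Z_i,Z_i'$ are those produced in step 4 of the earlier rounds, and they are zero for $i<0$.
\end{itemize}

\noindent For $j=0$ this holds with $Y_0=0$, by step 1 and (\ref{old}).

Assume that the claim holds up to some $j$, and let us draw the consequences of (a). Since $\kappa^K/a\to0$, changing $\eta_{i}$ to $\eta_{i-1}$ in the definitions of $G_i$ and $\tilde G_i$ gives equivalent metrics. Hence, for $1\leq i\leq j$:
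\begin{equation}\label{grow}
G_i\gtrsim\kappa^{2-\bar r}G_{i-1},\qquad \tilde G_i\gtrsim\kappa^{2-\bar r}\tilde G_{i-1}.
\end{equation}
It follows from (\ref{mono}) and (\ref{old}) that $\nabla\theta_i,\nabla\vartheta\in S_{\s_j}(th_j/a)$. So $\s_j$ and $\tilde\s_j$ are indeed scales, and:
\begin{equation}\label{parallel}
\nabla e_i^j\in S_{\s_j}(h_j/a)\qquad\mbox{ for all }i.
\end{equation}
Moreover, for $i\leq j$ and $p\in I\cup\{c\}$, repeated use of (a) gives:
\begin{equation}\label{age}
\begin{split}
&e_p^i\mbox{ is a combination of }\{e^j_q\}_{q\in I\cup\{c\}}\mbox{ with coefficients }\lesssim\kappa^{(j-i)\rho/2},\\
&\mbox{and }\;\nabla e_p^i\in S_{\s_j}(h_j).
\end{split}
\end{equation}
In steps 4--7 we pass from $j<N$ to $j+1$.

\smallskip

{\bf 4. (The step in the direction $s$)} Let:
$$T=(1-\kappa^{-\gamma})\kappa^{-j\gamma}\vartheta^2+Y_j=(1-\kappa^{-\gamma})(\Lambda e_s^j)^2+Y_j.$$
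In the coframe of $\tilde\s_j$, the coefficients of $Y_j$ are $\lesssim B/(\Lambda t)=1$ off the diagonal, and $\lesssim B/\Lambda^2\to0$ at the position $(s,s)$. The same holds for their derivatives, as $\tilde G_j\geq G_j$. Therefore Lemma \ref{lem_step} applies in the scale $\tilde\s_j$, to the $s$-th row of $T$ and the field $b^*$. We choose $J$ so that $\mu^J\geq\sigma^3$.

The lemma leaves an error $Z_j'\in S(\sigma^{-3}h_j^2,\mu^2\tilde G_j)$, and an error with zero $s$-th row. After discarding, the latter takes the form:
\begin{equation}\label{Zj}
Z_j=\sum_{p,q\in I\cup\{c\}}f_{pq}\,e_p^j\otimes e_q^j,\qquad f_{pq}\in S(t^2,\mu^2\tilde G_j).
\end{equation}
The updated field $b^*$ lies in $S(th_j/\mu,\mu^2\tilde G_j)$. Once (a) is known for $j+1$, the bound (\ref{grow}) gives $\tilde G_{j+1}\gtrsim(\kappa/\mu)\,\mu^2\tilde G_j$. Then (\ref{mono}) yields $b^*\in S_{\tilde\s_{j+1}}(th_{j+1})$, as required in (b).

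\smallskip

{\bf 5. (The error that has waited $m$ rounds)} Let $\s^+$ be defined like $\s_{j+1}$, but with $\eta_j$ in place of $\eta_{j+1}$. By (S1) it is a scale, $\s_j\prec\s^+$, and (\ref{parallel}) holds for it. We denote its metric by $G^+$, its coframe by $\{e_i\}$ and its frame by $\{X_i\}$.

Let $i=j-m\geq0$. Then $G^+\gtrsim\kappa G_i$, and the term of $G^+$ with $\vartheta^2$ is $\kappa^{(m+1)(2-\gamma)}$ times the corresponding term of $G_i$. By (\ref{param}), this gives:
$$G^+\gtrsim\mu^2\tilde G_i.$$
Thus the coefficients in (\ref{Zj}) for $Z_i$ belong to $S_{\s^+}(t^2)$. By (\ref{age}), its covectors belong to $S_{\s^+}(\kappa^{(m+1)\rho/2}h_{j+1})$. The choice of $t$ now implies:
\begin{equation}\label{inject}
Z_{j-m}\in S_{\s^+}(\kappa^{-1}h_{j+1}^2).
\end{equation}

\smallskip

{\bf 6. (The move in the directions $I$)} The triple:
$$\big(\s_j,\;(b^1,\ldots,b^{k-1},\sym\nabla\eta_j),\;P_j\big)$$
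is an $(n,k)$-state. We apply to it the move with ratio $\kappa$, rate $\rho$ and passive rate $\bar r$. It ends in a scale of height $h_{j+1}$, whose metric is at most $G^+$, so all its bounds hold in $\s^+$. In particular, the updated $b^1,\ldots,b^{k-1}$ belong to $S_{\s^+}(h_{j+1})$.

Until the end of step 7 we normalize $h_{j+1}=1$, and write $O(x)$ for an element of $S_{\s^+}(x)$. The move leaves a defect $P^++Y$. Here $P^+=O(1)$ is a quadratic form in $\{e_i\}_{i\in I}$ with $P^+\gtrsim\sum_{i\in I}e_i^2$, while $Y=O(\kappa^K)$ satisfies $Y(X_p,X_q)=0$ for $p,q\in I$.

Let $\bar u$ be the last component of the perturbation in this move, and let $\varphi=\nabla\bar u$. We have $\varphi=O(\kappa^K)$ by (\ref{move2}). Also $\nabla\varphi=O(1)$, because both $\sym\nabla\eta_j$ and its update are $O(1)$. The function $\bar u$ is not added to $u$. Instead, we use (\ref{borrow}) to combine $\N_{\sym\nabla\eta_j}(\bar u)$ with $\eta_j^2$. Up to a symmetric gradient, the terms $\eta_j^2+P_j+Z_{j-m}$ of (\ref{remain}) are then replaced by:
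$$M=(\eta_j+\varphi)^2+P^++Y+Z_{j-m},\qquad\mbox{ where }\eta_j=ae_c.$$

\smallskip

{\bf 7. (Absorbing the row $c$)} Let $\pi$ delete from a $1$-form its components along $e_s$ and $\{e_o\}_{o\in O}$. We complete the square by setting:
$$\eta_{j+1}=\frac{\pi\,M(X_c,\cdot)}{M(X_c,X_c)^{1/2}}.$$
With $a'=a+\varphi(X_c)$, we have $M(X_c,\cdot)=a'(\eta_j+\varphi)+O(\kappa^K)$ and $M(X_c,X_c)=a'^2+O(\kappa^K)$. Since $a'/a=1+O(\kappa^K/a)$, it follows that:
\begin{equation}\label{eta}
\eta_{j+1}=\eta_j+\pi\varphi+O(\kappa^K/a).
\end{equation}
This proves the second assertion in (a), and shows that $G_{j+1}$ is equivalent to $G^+$.

Next, $\pi\varphi=\varphi-\sum_{i\in O\cup\{s\}}\varphi(X_i)e_i$. By (\ref{parallel}) and (S2), both $\nabla e_i$ and $\nabla X_i$ are of order $1/a$. Hence $\nabla(\pi\varphi)=O(1)+O(\kappa^K/a)=O(1)$, and (\ref{eta}) gives $\nabla\eta_{j+1}=O(1)$. This completes (a), and with it (b).

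By the definition of $\eta_{j+1}$, the tensor $M-\eta_{j+1}^2$ vanishes on the pairs $(X_c,X_p)$ with $p\in I\cup\{c\}$. After discarding, it is therefore the sum of a quadratic form $P_{j+1}$ in $\{e_i\}_{i\in I}$, and a symmetric product $Y_{j+1}$ of $e_s$ and a $1$-form. The $s$-th row of $\eta_{j+1}^2$ is zero and that of $M$ is $O(a\kappa^K)$, so $Y_{j+1}=O(B)$. On the pairs $(X_p,X_q)$ with $p,q\in I$, the relations (\ref{inject}) and (\ref{eta}) give:
$$P_{j+1}=\varphi^2+P^++O(\kappa^{-1})-\big(\varphi+O(\kappa^K/a)\big)^2=P^++O(\kappa^{-1}).$$
Thus (c) holds for $j+1$, and the induction is complete.

\smallskip

{\bf 8. (End of proof of (ii))} We take $R'=R_N$, $\;h'=th_N=h/\sigma$, and:
$$\theta_i'=e_i^N\;\;(i\in I),\qquad \theta_s'=\Lambda e_s^N=\kappa^{-N\gamma/2}\vartheta,\qquad \theta_c'=\eta_N,\qquad \theta_o'=\sigma^{-r/2}\theta_o\;\;(o\in O).$$
By (\ref{Nlarge}), each of these covectors is a constant multiple, with factor at least $1$, of the corresponding covector in $\s_N$, and also of that in $\tilde\s_N$. Therefore $\s\prec\s_N\prec\s'$ and $\tilde\s_N\prec\s'$. By (S1), (a) and (b), the pair $\s'$ is a scale, and all updated fields $b^p$ lie in $S_{\s'}(h')$. By (\ref{grow}), its metric dominates $G_j$ and $\mu^2\tilde G_j$ for all $j<N$.

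In the coframe $\theta'$, the coefficients of $Y_N$ are $\lesssim B/\Lambda=t$. Those of $Z_i$, for $i\geq N-m$, are $\lesssim t^2\kappa^{m\rho}\leq\kappa^{-1}$ by (\ref{Zj}) and (\ref{age}). Those of $Z_i'$ are $\lesssim\sigma^{-1}$. The same bounds hold for their derivatives. Hence $R'$ differs from $\theta_c'^2+\theta_s'^2+P_N$ by a term in $S_{\s'}(x h'^2)$ with $x\to0$, and $(\s',b',R')$ is an $(n+2,k)$-state.

Each of the finitely many contributions to $u$, $z$ and $Z$ is bounded by a power of $\kappa$, in a scale whose metric is dominated by that of $\s'$ and whose height is at most $\sigma h'$. This gives (\ref{move2}). Finally, (a) implies $\eta_N^2\lesssim\theta_c^2+\kappa^{2K}Q$, so the three bounds in (ii) follow from (\ref{Nlarge}).

\smallskip

{\bf 9. (Proof of (i))} We now take $O=\{n+2,\ldots,d\}$ and $b^*=b^{k+1}$, and delete the index $c$ together with all terms containing $\eta_j$. In step 6, the move uses the fields $b^1,\ldots,b^k$, and $M=P^++Y+Z_{j-m}$. In step 7 no square needs to be completed. After discarding, $M$ is the sum of $P_{j+1}=P^++O(\kappa^{-1})$ and $Y_{j+1}=O(\kappa^K)$. The other steps are unchanged.
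\end{proof}

\bigskip

\noindent {\bf Proof of Theorem \ref{thm_stage}}

\smallskip

{\bf 1. (One more direction and one more codimension)} Let $\rho<2/3$ be an $(n,k)$-rate, with $n<d$. We claim that every positive number below:
\begin{equation}\label{boost}
\frac{n\rho+\min\{1,2-2\rho\}}{n+1}
\end{equation}
is an $(n+1,k+1)$-rate. Take $\gamma$ with $\rho<\gamma<\min\{1,2-2\rho\}$. By Lemma \ref{lem_key}(i) and Lemma \ref{lem_reset}, there is a move that multiplies $\theta_1,\ldots,\theta_n$ by $\sigma^{(\epsilon-\rho)/2}$ and $\theta_{n+1}$ by $\sigma^{(\epsilon-\gamma)/2}$. We compose $n+1$ such moves, each with ratio $\sigma^{1/(n+1)}$, letting each active direction play the role of $\theta_{n+1}$ once. This gives the rate $\frac{n\rho+\gamma}{n+1}-\epsilon$, and proves the claim.

\smallskip

{\bf 2. (Codimension one)} We claim that every $\rho\in(0,1/2)$ is an $(n,1)$-rate, for all $n\leq d$. This is clear for $n=0$, and for $n=1$ it follows from step 1 applied to $(n,k)=(0,0)$. We now pass from $n$ to $n+2$.

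Fix $\rho<1/2$ and $\gamma=2\rho$. We apply Lemma \ref{lem_key}(ii) consecutively $J$ times, with the ratio $\lambda=\sigma^{1/J}$, and we interchange the last two active directions after each move. After $j$ moves, let $Q_j$ be the sum of the squares of the first $n$ covectors. Let $U_j$ and $W_j$ be the squares of the covectors that will play the roles of $\theta_{n+2}$ and $\theta_{n+1}$ in the next move. With $\rho_1=\rho-\epsilon$, the lemma gives:
$$Q_{j+1}\lesssim\lambda^{-\rho_1}Q_j,\qquad U_{j+1}\lesssim\lambda^{-2\rho_1}(Q_j+U_j+W_j),\qquad W_{j+1}\lesssim U_j+\lambda^\epsilon Q_j.$$
Writing $H=Q_0+U_0+W_0$, we obtain by induction on $j$:
$$Q_j\lesssim\lambda^{-j\rho_1}H,\qquad U_j\lesssim\lambda^{2-(j+1)\rho_1}H,\qquad W_j\lesssim\lambda^{2-j\rho_1}H.$$
Thus $Q_J+U_J+W_J\lesssim\sigma^{2/J-\rho_1}H$. By Lemma \ref{lem_reset}, $\rho_1-2/J$ is an $(n+2,1)$-rate. Since $\rho<1/2$, $\epsilon$ and $J$ are arbitrary, the claim follows.

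\smallskip

{\bf 3. (The recursion)} It suffices to consider $k\leq d-1$. Put $n_0=d-k+1\geq2$, and define:
$$\varrho_{n_0}=\frac12,\qquad \varrho_{n+1}=\frac{n\varrho_n+2-2\varrho_n}{n+1},\qquad\mbox{ so that }\quad \frac23-\varrho_{n+1}=\frac{n-2}{n+1}\Big(\frac23-\varrho_n\Big).$$
All $\varrho_n$ lie in $[1/2,2/3]$. By step 2 and (\ref{boost}), every positive number below $\varrho_n$ is an $(n,n-n_0+1)$-rate. The quantity $n(n-1)(n-2)(\frac23-\varrho_n)$ does not depend on $n$. Hence $\varrho_d=\frac23-\frac\nu6=\rho_0$, and every $\rho\in(0,\rho_0)$ is a $(d,k)$-rate.

\smallskip

{\bf 4. (End of proof)} Let $h=\delta^{1/2}l$ and $\theta_i=\delta^{1/2}\,\mathrm{d}x_i$, so that $G=l^{-2}\Id_d$. The assumptions (\ref{stage_ass}) say that $(\s,b,R)$ is a $(d,k)$-state. Apply the move with ratio $\sigma$ and rate $\rho$. There are no passive directions, so $Z=0$. In the final scale:
$$h'^2G'=\delta\sigma^{-\rho}\Id_d,\qquad h'G'=\frac{\delta^{1/2}}l\sigma^{1-\rho}\Id_d,\qquad G'\leq\frac{\sigma^2}{l^2}\Id_d.$$
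The bounds $R'\in S_{\s'}(h'^2)$ and $\nabla^2u=b'-b\in S_{\s'}(h')$ give (\ref{stage1}). The bounds (\ref{move2}) give (\ref{stage2}), after increasing $K$. \qed

\section{The Nash-Kuiper scheme in $\mathcal{C}^{1,\alpha}$: a proof of Theorem \ref{th_NK}}\label{sec_NK}

{\bf 1. (Parameters)} Since $\rho_0/(2-\rho_0)=\alpha_0$, we can choose $\bar\rho<\rho<\rho_0$ such that:
\begin{equation}\label{rhobar}
\alpha<\frac{\bar\rho}{2-\bar\rho}<\frac\beta2.
\end{equation}
For a large $\sigma$ and a small $l_0$, fixed below in this order, set:
$$\delta_q=\delta_0\sigma^{-q\bar\rho},\qquad l_q=l_0\sigma^{-q(1-\bar\rho/2)}.$$
Starting from $(v_0,w_0)=(v,w)$, we construct smooth $v_q,w_q$ on $\omega+B_{3l_q}(0)$. Their defect $\D_q=A-\frac12(\nabla v_q)^T\nabla v_q-\sym\nabla w_q$ and the Hessian of $v_q$ will satisfy on that set:
\begin{equation}\label{ind}
\|\D_q-\delta_q\Id_d\|_0\leq\epsilon_0\delta_q,\qquad \|\nabla^2v_q\|_0\leq\epsilon_0\frac{\delta_q^{1/2}}{l_q}.
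\end{equation}
For $q=0$ this holds when $l_0$ is small. We also require $\|\nabla^2w_0\|_0\leq\delta_0^{1/2}/l_0$.

\smallskip

{\bf 2. (Applying the stage)} Write $\delta=\delta_q$ and $l=l_q$. Let $\bar v,\bar w,\bar A$ be the mollifications of $v_q,w_q,A$ at the scale $l$, and let $\bar\D$ be their defect, defined on $\omega+B_{2l}(0)$. It differs from $\D_q\ast\phi_l$ by a commutator, so Lemma \ref{lem_moll} and (\ref{ind}) give, for all $j\geq0$:
$$\|\nabla^{(j)}(\bar\D-\delta\Id_d)\|_0\leq C_j\epsilon_0\frac{\delta}{l^j},\qquad \|\nabla^{(j+2)}\bar v\|_0\leq C_j\frac{\delta^{1/2}}{l^{j+1}}.$$
We fix $\epsilon_0\in(0,1)$ so that $C_0\epsilon_0\leq1/4$. Take $\chi\in\mathcal{C}_c^\infty(\omega+B_{2l}(0),[0,1])$, equal to $1$ on $\omega+B_l(0)$, with $|\nabla^{(j)}\chi|\leq C_jl^{-j}$. For large $\sigma$, the fields:
$$R=(\delta-\delta_{q+1})\Id_d+\chi(\bar\D-\delta\Id_d),\qquad b^p=\frac{\chi}{\sqrt2}\nabla^2\bar v^p$$
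satisfy (\ref{stage_ass}) with constants that depend only on $d,k$. With $u,z$ given by Theorem \ref{thm_stage}, we define:
$$v_{q+1}=\bar v+\sqrt2u,\qquad w_{q+1}=\bar w+z-\sqrt2(\nabla\bar v)^Tu.$$
On the set $\omega+B_l(0)$, which contains $\omega+B_{3l_{q+1}}(0)$ for large $\sigma$, we have:
$$\D_{q+1}-\delta_{q+1}\Id_d=(A-\bar A)+\big(R-\N_b(u)-\sym\nabla z\big).$$
Consequently, by (\ref{stage1}):
$$\|\D_{q+1}-\delta_{q+1}\Id_d\|_0\leq C\|A\|_{0,\beta}\,l_q^\beta+C\sigma^{\bar\rho-\rho}\delta_{q+1},\qquad \|\nabla^2v_{q+1}\|_0\leq C\sigma^{\bar\rho-\rho}\frac{\delta_{q+1}^{1/2}}{l_{q+1}}.$$
We fix $\sigma$ so large that $C\sigma^{\bar\rho-\rho}\leq\epsilon_0/2$ and $\sigma^{1-\bar\rho}\geq2$. By (\ref{rhobar}), the quotient $l_q^\beta/\delta_{q+1}$ decreases in $q$. Hence (\ref{ind}) holds for $q+1$, provided that $l_0$ is small, independently of $q$.

\smallskip

{\bf 3. (Convergence)} From now on, constants $C'$ may depend on $\sigma$ and $\|\nabla v\|_0$, but not on $q$ or $l_0$. By (\ref{stage2}), (\ref{ind}) and Lemma \ref{lem_moll}:
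\begin{equation}\label{incr}
\|\nabla^{(j)}(v_{q+1}-v_q)\|_0\leq C'\delta_q^{1/2}l_q^{1-j}\qquad\mbox{ for }j=0,1,2.
\end{equation}
In particular, $\|\nabla v_q\|_0\leq C'$. Mollification does not increase the supremum norm, so $\|\nabla^2w_{q+1}\|_0\leq\|\nabla^2w_q\|_0+C'\delta_q^{1/2}/l_q$. The quotient $\delta_q^{1/2}/l_q$ at least doubles at each stage, and therefore $\|\nabla^2w_q\|_0\leq C'\delta_q^{1/2}/l_q$. It follows that (\ref{incr}) also holds for $w_{q+1}-w_q$.

We multiply both increments by a cut-off at the scale $l_{q+1}$, equal to $1$ on $\bar\omega$. By interpolation, the resulting functions have $\mathcal{C}^{1,\alpha}(\R^d)$ norms at most $C'\delta_q^{1/2}l_q^{-\alpha}$, and these bounds are summable by (\ref{rhobar}). Thus $(v_q,w_q)$ converges in $\mathcal{C}^{1,\alpha}(\bar\omega)$. The limit solves (\ref{VK}) because $\D_q\to0$. It lies uniformly within $C'l_0$ of $(v,w)$, and $l_0$ can be taken arbitrarily small. \qed

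\section{A proof of Theorem \ref{th_final}}\label{sec_final}

The strict inequality in the assumption persists on the closure of a bounded neighbourhood $\omega'$ of $\bar\omega$. Choose $\delta_0\in(0,1)$ so small that it still holds with $A-2\delta_0\Id_d$ in place of $A$. We approximate $v,w$ in $\mathcal{C}^1(\bar\omega')$ by smooth $v_1,w_1$, and $A$ by a smooth $A_1$ with $\|A-A_1\|_0\leq\epsilon_0\delta_0/2$. We may assume that $\|v-v_1\|_0+\|w-w_1\|_0\leq\epsilon/3$, and that the defect of $(v_1,w_1)$ relative to $A_1-\delta_0\Id_d$ is positive definite.

Lemma \ref{lem_pre} now gives a smooth pair within $\epsilon/3$ of $(v_1,w_1)$, whose defect relative to $A_1-\delta_0\Id_d$ is at most $\epsilon_0\delta_0/2$. This pair satisfies the assumption of Theorem \ref{th_NK}, which provides a $\mathcal{C}^{1,\alpha}$ solution within a further $\epsilon/3$. \qed

\medskip

\noindent To prove Corollary \ref{cor_MA}, it is enough to approximate a smooth $v$. For $w(x)=-Lx$ with large $L$, the pair $(v,w)$ satisfies the assumption of Theorem \ref{th_final}. We apply that theorem with $\beta=1$, noting that $\alpha_0\leq1/2$, and then apply $\mathfrak{C}$ to (\ref{VK}). \qed

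\section{Application: isometric immersions}\label{sec_II}

In this section we prove Theorem \ref{th_II}. We keep $\bar\rho,\rho,\delta_q,l_q$ from section \ref{sec_NK}. The parameters are now chosen in the order $\epsilon_0$, $\sigma$, $\delta_0$, $l_0$. Constants $C$ and $C_j$ may depend on the upper and lower bounds for the eigenvalues of $g$, and constants $C'$ may also depend on $\sigma$. None of them depends on $\delta_0$, $l_0$ or the initial immersion.

\smallskip

{\bf 1. (The initial immersion)} The map $y$ remains a strictly short immersion on the closure of a smooth contractible neighbourhood $\omega'$ of $\bar\omega$. For small $\delta_0$ it is strictly short also for smooth metrics close to $g-\delta_0\Id_d$. By the Nash-Kuiper theorem \cite{Nash,Kuiper} and mollification, there is a smooth immersion $y_0$ of $\bar\omega'$, uniformly as close to $y$ as we wish, with:
$$\|g-(\nabla y_0)^T\nabla y_0-\delta_0\Id_d\|_0\leq\epsilon_0\delta_0.$$
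As $\bar\omega'$ is contractible, $y_0$ has a smooth orthonormal normal frame $E^0=(E_1^0,\ldots,E_k^0)$. We take $l_0$ so small that $\|\nabla^2y_0\|_0+\|\nabla E^0\|_0\leq\epsilon_0\delta_0^{1/2}/l_0$.

We construct $y_q$ on $\omega+B_{3l_q}(0)$ such that (\ref{ind}) holds with $y_q$ in place of $v_q$ and with $\D_q=g-(\nabla y_q)^T\nabla y_q$, and such that:
\begin{equation}\label{close}
\|\nabla y_q-\nabla y_0\|_0\leq C'\delta_0^{1/2}.
\end{equation}

\smallskip

{\bf 2. (Applying the stage)} Write $\delta=\delta_q$, $l=l_q$ and $\bar y=y_q\ast\phi_l$. For small $\delta_0$, the pair $(\nabla\bar y,E^0\ast\phi_l)$ is uniformly close to $(\nabla y_0,E^0)$. We project $E^0\ast\phi_l$ onto the normal spaces of $\bar y$ and orthonormalize it. This gives a normal frame $E$ of $\bar y$, which is a fixed smooth function of that pair on a fixed compact set. By Lemma \ref{lem_moll} and the chain rule:
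\begin{equation}\label{frame}
\|\nabla^{(j+1)}\bar y\|_0+\|\nabla^{(j)}E\|_0\leq C_j\frac{\delta^{1/2}}{l^j}\qquad\mbox{ for all }j\geq1.
\end{equation}
We define $R$ as in section \ref{sec_NK}, using $\bar\D=g\ast\phi_l-(\nabla\bar y)^T\nabla\bar y$, and we put $b^p=\chi\langle\nabla^2\bar y,E_p\rangle$. These fields satisfy (\ref{stage_ass}). With $u,z$ given by Theorem \ref{thm_stage}, set:
$$y_{q+1}=\bar y+\sum_{p=1}^ku^pE_p+\psi,\qquad \psi=\frac12\nabla\bar y\,\big((\nabla\bar y)^T\nabla\bar y\big)^{-1}z.$$
We have $\langle\partial_i\bar y,\psi\rangle=z_i/2$. On $\omega+B_l(0)$ we also have $\langle\partial_i\bar y,\partial_jE_p\rangle=-b^p_{ij}$. Hence, on that set:
\begin{equation*}
\begin{split}
&(\nabla y_{q+1})^T\nabla y_{q+1}-(\nabla\bar y)^T\nabla\bar y=\N_b(u)+\sym\nabla z+\mathcal{R},\\
&\mathcal{R}=-2\langle\nabla^2\bar y,\psi\rangle+2\,\sym\big((E\nabla u)^T\Gamma\big)+\Gamma^T\Gamma,\qquad \Gamma=\sum_pu^p\nabla E_p+\nabla\psi.
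\end{split}
\end{equation*}
By (\ref{stage2}) and (\ref{frame}), $|\psi|\leq C'\delta l$, $\;|\Gamma|\leq C'\delta$ and $|\nabla u|\leq C'\delta^{1/2}$. Thus $|\mathcal{R}|\leq C'\delta^{3/2}$. The same bounds show that $\nabla^2y_{q+1}$ differs from $\nabla^2\bar y+\sum_p\nabla^2u^p\,E_p$ by at most $C'\delta/l$. In view of (\ref{stage1}), we conclude that:
\begin{equation*}
\begin{split}
&\|\D_{q+1}-\delta_{q+1}\Id_d\|_0\leq C\|g\|_{0,\beta}\,l_q^\beta+\big(C\sigma^{\bar\rho-\rho}+C'\delta_0^{1/2}\big)\delta_{q+1},\\
&\|\nabla^2y_{q+1}\|_0\leq\big(C\sigma^{\bar\rho-\rho}+C'\delta_0^{1/2}\big)\frac{\delta_{q+1}^{1/2}}{l_{q+1}}.
\end{split}
\end{equation*}
Taking $\sigma$ large, then $\delta_0$ small, and then $l_0$ small, we recover (\ref{ind}) for $q+1$.

\smallskip

{\bf 3. (End of proof)} The increments $y_{q+1}-y_q$ satisfy (\ref{incr}). Summing the bounds with $j=1$ gives (\ref{close}) for $q+1$, with a constant independent of $q$, so the induction closes. As in section \ref{sec_NK}, the sequence $y_q$ converges in $\mathcal{C}^{1,\alpha}(\bar\omega)$ to a solution of (\ref{II}), which lies uniformly within $C'l_0$ of $y_0$. \qed

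\end{document}
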